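\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Hyp{\mathbb H}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\title{Crossings, minimal fillings and the energy of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Agol, Marques and Neves proved that a non-split link has M\"obius cross energy at least $2\pi^2$. We raise this bound to $2\pi^2+4\pi(k-1)$, where $k$ is the absolute linking number or the overcrossing number, and we prove a stability estimate with the optimal exponent. The argument is elementary. Using area-minimizing currents in hyperbolic space, we also obtain the sharp inequality, with its case of equality, for linked submanifolds of all dimensions.
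\end{abstract}

\maketitle

\section{Introduction}

By a \emph{link} we mean two rectifiable closed curves $\gamma_1,\gamma_2:S^1\to S^3\subset\R^4$ with disjoint images. It is \emph{non-split} if no smoothly embedded sphere separates the two images. Its \emph{M\"obius cross energy} is
$$
E(\gamma_1,\gamma_2)=\int_{S^1\times S^1}\frac{|\gamma_1'(s)||\gamma_2'(t)|}{|\gamma_1(s)-\gamma_2(t)|^2}\,ds\,dt .
$$
This quantity is unchanged by M\"obius transformations and by stereographic projection \cite{fhw}, so links in $\R^3$ are included. The standard Hopf link
$$
\hat\gamma_1(s)=(e^{is},0),\qquad \hat\gamma_2(t)=(0,e^{it}),\qquad s,t\in \R/2\pi\Z,
$$
in $S^3\subset\C^2$ has energy $2\pi^2$.

Two lower bounds are known. The Gauss integral for the linking number gives $E\geq 4\pi|\lk(\gamma_1,\gamma_2)|$, and crossing numbers can be estimated in the same way \cite{fh,fhw}. The second bound is much deeper. Agol, Marques and Neves \cite{amn} proved the conjecture of Freedman, He and Wang \cite{fhw} that $E\geq 2\pi^2$ for all non-split links, with equality only for M\"obius images of the standard Hopf link. Their proof combines a theorem of He \cite{he} on the topology of minimizers with the min-max theory behind the solution of the Willmore conjecture \cite{mn}. Recently Li and Li \cite{lili} computed the Hessian of $E$ at the Hopf link and showed that $2\pi^2$ is an isolated critical value.

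Our first result contains both bounds. If the link is smoothly embedded, its \emph{overcrossing number} $c(\gamma_1,\gamma_2)$ is the least number of times that $\gamma_1$ passes over $\gamma_2$ in a diagram of the link.

\subsection{Main Theorem}{\em Let $(\gamma_1,\gamma_2)$ be a non-split link. Put $k=|\lk(\gamma_1,\gamma_2)|$ if this number is not zero, and $k=2$ otherwise. Then
\begin{equation}\label{main}
E(\gamma_1,\gamma_2)\geq 2\pi^2+4\pi(k-1).
\end{equation}
For a smoothly embedded link, \eqref{main} also holds with $k=c(\gamma_1,\gamma_2)$.

Moreover, if $E(\gamma_1,\gamma_2)\leq 2\pi^2+1$, there is a M\"obius transformation $F$ of $S^3$ such that the constant speed parametrizations $\tilde\gamma_i:\R/2\pi\Z\to S^3$ of $F\circ\gamma_i$ satisfy
\begin{equation}\label{stab}
\|\tilde\gamma_1-\hat\gamma_1\|_{H^1}^2+\|\tilde\gamma_2-\hat\gamma_2\|_{H^1}^2\leq C\big(E(\gamma_1,\gamma_2)-2\pi^2\big),
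\end{equation}
where $C$ is a universal constant.}

\medskip

For every $k\geq2$, \eqref{main} exceeds the previous bound $4\pi k$ by $2\pi^2-4\pi$. For instance, the Whitehead link needs energy at least $2\pi^2+4\pi\approx 32.3$, rather than $8\pi\approx25.1$. The estimate \eqref{stab} includes the rigidity statement of \cite{amn}, and its exponent is optimal (Remark \ref{optimal}). The proof uses neither min-max theory nor the results of \cite{amn,he}.

Our second result removes the restriction on the dimension. Let $p,q\geq1$, and let $\Gamma_1,\Gamma_2\subset S^{p+q+1}$ be disjoint closed $C^1$ submanifolds of dimensions $p$ and $q$. We call them \emph{linked} if they are oriented and have nonzero linking number, or if their linking number modulo $2$ is nonzero. Their M\"obius invariant energy is
$$
E(\Gamma_1,\Gamma_2)=\int_{\Gamma_1}\left(\int_{\Gamma_2}\frac{dy}{|x-y|^{2q}}\right)^{p/q}dx,
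$$
which for $p=q$ is the double integral of $|x-y|^{-2p}$. We write $\sigma_m$ for the volume of the unit $m$-sphere.

\subsection{Theorem}\label{higher}{\em If $\Gamma_1,\Gamma_2\subset S^{p+q+1}$ are linked, then
\begin{equation}\label{pq}
E(\Gamma_1,\Gamma_2)\geq 2^{-p}\sigma_p\,\sigma_q^{p/q}.
\end{equation}
Equality holds if and only if a M\"obius transformation takes $(\Gamma_1,\Gamma_2)$ to the pair of unit spheres of $\R^{p+1}\times\{0\}$ and $\{0\}\times\R^{q+1}$.

If in addition $p=q$ and the submanifolds are oriented, then}
\begin{equation}\label{pp}
E(\Gamma_1,\Gamma_2)\geq 2^{-p}\sigma_p^2+\sigma_{2p}\big(|\lk(\Gamma_1,\Gamma_2)|-1\big).
\end{equation}

\medskip

Returning to curves, we expect the optimal inequality to be $E\geq 2\pi^2|\lk|$, with equality for multiple covers of the Hopf link. We have not been able to prove this in general. We do prove it when one component is planar or spherical, and we show that the coefficient $4\pi$ of the Gauss bound is not optimal.

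\subsection{Theorem}\label{large}{\em Let $(\gamma_1,\gamma_2)$ be a link in $S^3$.
\begin{itemize}
\item[(i)] If $\gamma_2$ lies on a round $2$-sphere, then $E(\gamma_1,\gamma_2)\geq2\pi^2|\lk(\gamma_1,\gamma_2)|$. This is sharp for every value of the linking number.
\item[(ii)] In general $E(\gamma_1,\gamma_2)\geq(4\pi+\varepsilon_0)|\lk(\gamma_1,\gamma_2)|$, for a universal constant $\varepsilon_0>0$.
\end{itemize}}

\medskip

Here is an outline of the argument. We count crossings by projecting along great circles of $S^3$ instead of straight lines of $\R^3$. The kernel of the resulting integral is smaller than $|x-y|^{-2}$ by a definite amount, and the difference is least when $x\perp y$. This gives
$$
E(\gamma_1,\gamma_2)\geq 4\pi k+\Big(\frac12-\frac1\pi\Big)L(\gamma_1)L(\gamma_2),
$$
where $L$ denotes length in $S^3$. The convex hulls of the two components meet, and a M\"obius transformation moves a common point to the origin. Both lengths are then at least $2\pi$, and \eqref{main} follows.

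In higher dimensions a convex hull says nothing about volume. We span each $\Gamma_i$ by an area-minimizing current in hyperbolic space and move a common point of the two currents to the origin. A monotonicity formula then shows that each $\Gamma_i$ satisfies Jensen's inequality for nonnegative convex functions, with the constant of a great sphere.

\subsection{Remark} Several ingredients come from earlier work. The spherical linking integral is due to Kuperberg \cite{kuperberg} and to DeTurck and Gluck \cite{dg}; see also \cite{sv}. The length bound is the classical lemma in the proof of Fenchel's theorem \cite{horn}. Minimal fillings of linked submanifolds were used by Bombieri and Simon \cite{bs} for Gehring's problem, and the Plateau problem at infinity in hyperbolic space goes back to Anderson \cite{anderson}. Lemma \ref{jensen} with $\phi=1$ is the monotonicity formula of Choe and Gulliver \cite{cg}. The vector field in its proof is a variant of those that Brendle and Hung \cite{bh} and Naff and Zhu \cite{nz} constructed for the prescribed point problem, with an arbitrary convex function in place of their particular one.

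\section{Counting crossings}

In this section $X_1,X_2$ are closed oriented manifolds of the same dimension $p\geq1$, and $\gamma_i:X_i\to S^{2p+1}$ are Lipschitz maps with disjoint images. Integrals over $\gamma_i$ are taken with respect to $p$-dimensional volume, counted with multiplicity, and
$$
E(\gamma_1,\gamma_2)=\int_{\gamma_1}\int_{\gamma_2}|x-y|^{-2p}\,dy\,dx .
$$
Rectifiable curves are included, after parametrizing them with constant speed.

Define
$$
\Phi:X_1\times X_2\times(0,\infty)\to S^{2p+1},\qquad \Phi(s,t,\lambda)=\frac{\gamma_1(s)-\lambda\gamma_2(t)}{|\gamma_1(s)-\lambda\gamma_2(t)|},
$$
and let $N(u)$ be the number of points of $\Phi^{-1}(u)$. We only consider points $u$ outside the images of $\pm\gamma_1$ and $\pm\gamma_2$, which excludes a null set. For such $u$, the number $N(u)$ counts the pairs $(s,t)$ for which $\gamma_1(s)$ lies on the shortest arc from $\gamma_2(t)$ to $u$.

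\subsection{Lemma}\label{count}{\em For almost every $u\in S^{2p+1}$ the following hold.
\begin{itemize}
\item[(i)] $N(u)\geq|\lk(\gamma_1,\gamma_2)|$ and $N(u)\equiv\lk(\gamma_1,\gamma_2)\pmod 2$.
\item[(ii)] If $(\gamma_1,\gamma_2)$ is a non-split link in $S^3$, then $N(u)\geq1$.
\item[(iii)] If it is a smoothly embedded link in $S^3$, then $N(u)\geq c(\gamma_1,\gamma_2)$.
\end{itemize}}

\begin{proof}
With $\lambda=\tan\vartheta$, the map $\Phi$ extends to a Lipschitz map on $X_1\times X_2\times[0,\pi/2]$. On the two ends it factors through $X_1$ and $X_2$, which have dimension $p<2p$. So it pushes the fundamental class forward to a cycle, which is $d$ times $S^{2p+1}$ for some integer $d$.

For smooth maps and a regular value $u$, the signed count of $\Phi^{-1}(u)$ is, up to an overall sign, the intersection number of $\gamma_1$ with the geodesic cone over $\gamma_2$ with vertex $u$. Thus $d=\pm\lk(\gamma_1,\gamma_2)$. The same holds for Lipschitz maps, since neither side changes under uniformly small perturbations. By the area formula, for almost every $u$ the set $\Phi^{-1}(u)$ is finite, the Jacobian of $\Phi$ exists and is nonzero at each of its points, and the signs add up to $d$. This proves (i).

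Now let $p=1$, and project stereographically so that $u$ goes to $\infty$ and $-u$ goes to $0$. Then $N(u)$ counts the pairs $(s,t)$ such that $\gamma_1(s)$ and $\gamma_2(t)$ lie on the same ray from $0$, with $\gamma_1(s)$ further out.

Suppose $N(u)=0$. By compactness, each direction $\omega\in S^2$ has a neighborhood $U$ and a number $h_U>0$ such that, on the rays with direction in $U$, we have $|\gamma_1|<h_U<|\gamma_2|$. A partition of unity gives a smooth function $h:S^2\to(0,\infty)$ with the same property on every ray. The sphere $\{h(\omega)\omega:\omega\in S^2\}$ splits the link, and (ii) follows.

For (iii), take $u$ to be a regular value of $\Phi$. The crossings of $\gamma_1$ over $\gamma_2$ in the radial projection to $S^2$ are then transverse, and their number is stable under $C^1$-small perturbations of the link. A generic such perturbation gives a diagram with exactly $N(u)$ of them.
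\end{proof}

For $\tau\in[-1,1)$ set
$$
J(\tau)=\sqrt{1-\tau^2}\int_0^\infty\frac{\lambda^p\,d\lambda}{(1-2\lambda\tau+\lambda^2)^{p+1}},\qquad
D(\tau)=\frac{1}{(2-2\tau)^p}-\frac{\sigma_{2p}}{\sigma_{2p+1}}J(\tau).
$$

\subsection{Proposition}\label{defect}{\em If $N(u)\geq k$ for almost every $u$, then}
$$
E(\gamma_1,\gamma_2)\geq\sigma_{2p}\,k+\int_{\gamma_1}\int_{\gamma_2}D(\langle x,y\rangle)\,dy\,dx .
$$

\begin{proof}
Write $x=\gamma_1(s)$ and $y=\gamma_2(t)$ in local coordinates. Almost everywhere,
$$
|{\rm Jac}\,\Phi|=\frac{\lambda^p\,|\det(x,y,\partial_{s_1}x,\dots,\partial_{s_p}x,\partial_{t_1}y,\dots,\partial_{t_p}y)|}{|x-\lambda y|^{2p+2}} .
$$
The determinant is at most $|x\wedge y|=\sqrt{1-\langle x,y\rangle^2}$ times the product of the two volume elements. Integrating in $\lambda$ and using the area formula, we get
$$
\sigma_{2p+1}\,k\leq\int_{S^{2p+1}}N(u)\,du\leq\int_{\gamma_1}\int_{\gamma_2}J(\langle x,y\rangle)\,dy\,dx .
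$$
Since $|x-y|^2=2-2\langle x,y\rangle$, this is the assertion.
\end{proof}

The next lemma collects what we need to know about $D$.

\subsection{Lemma}\label{kernel}{\em
\begin{itemize}
\item[(i)] $D(0)=2^{-p}-\sigma_{2p}/\sigma_p^2$.
\item[(ii)] $D$ is positive and convex on $[-1,1)$.
\item[(iii)] If $p=1$, then $\displaystyle D(\tau)\geq\frac{\pi-2}{2\pi}+\frac{\pi-3}{2\pi}\,\tau^2$.
\end{itemize}}

\begin{proof}
Item (i) follows from
$$
J(0)=\int_0^{\pi/2}\sin^p\vartheta\cos^p\vartheta\,d\vartheta=\frac{\sigma_{2p+1}}{\sigma_p^2}.
$$

For (ii), put $a=(1-\tau)/2\in(0,1]$ and substitute $\lambda^{1/2}-\lambda^{-1/2}=2\sqrt a\,v$. Then
$$
\lambda+\lambda^{-1}-2\tau=4a(1+v^2),\qquad \frac{d\lambda}{\lambda}=\frac{2\sqrt a\,dv}{\sqrt{1+av^2}},
$$
so that
$$
J(\tau)=(4a)^{-p}\int_\R\sqrt{\frac{1-a}{1+av^2}}\;\frac{dv}{(1+v^2)^{p+1}} .
$$
We have $\int_\R(1+v^2)^{-p-1}dv=\sigma_{2p+1}/\sigma_{2p}$ and
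$$
1-\sqrt{\frac{1-a}{1+av^2}}=\frac{a(1+v^2)}{g_v(a)},\qquad g_v(a)=1+av^2+\sqrt{(1+av^2)(1-a)} .
$$
Therefore
$$
D(\tau)=\frac{\sigma_{2p}}{4^p\sigma_{2p+1}}\int_\R\frac{a^{1-p}}{g_v(a)}\,\frac{dv}{(1+v^2)^p}.
$$
Each $g_v$ is positive and concave, so $1/g_v$ is log-convex. So is $a^{1-p}$. Hence the integrand is a positive convex function of $a$, which proves (ii).

Now let $p=1$ and $|\tau|<1$. Differentiating
$$
\int_0^\infty\frac{d\lambda}{1-2\lambda\tau+\lambda^2}=\frac{\pi/2+\arcsin\tau}{\sqrt{1-\tau^2}}
$$
with respect to $\tau$ gives
$$
J(\tau)=\frac{\sqrt{1-\tau^2}+\tau\arcsin\tau+\pi\tau/2}{2(1-\tau^2)} .
$$
Since $\sigma_2/\sigma_3=2/\pi$, it follows that
$$
\pi D(\tau)=\frac{\pi/2-\tau\arcsin\tau-\sqrt{1-\tau^2}}{1-\tau^2}=\frac1{1-\tau^2}\int_{|\tau|}^1\arcsin w\,dw .
$$
Write $\arcsin w=\sum_{j\geq0}a_jw^{2j+1}$, where $a_0=1$ and all $a_j$ are positive. Then
$$
\pi D(\tau)=\sum_{j\geq0}\frac{a_j}{2j+2}\,(1+\tau^2+\dots+\tau^{2j}).
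$$
This is a power series in $\tau^2$ with positive coefficients. Its constant term is $\pi/2-1$, and the coefficient of $\tau^2$ is $(\pi/2-1)-1/2$. This proves (iii), the case $\tau=-1$ following by continuity.
\end{proof}

\section{Proof of the Main Theorem}

We first recall how M\"obius transformations act. Let $A$ be a Lorentz transformation of $\R^{1,n+1}$ that preserves the future light cone. The equation
\begin{equation}\label{lorentz}
A(1,x)=\kappa(x)\,(1,F(x)),\qquad |x|\leq1,
\end{equation}
defines a positive function $\kappa$ and a projective transformation $F$ of the closed unit ball of $\R^{n+1}$. These transformations preserve convex hulls, act transitively on the open ball, and restrict to the M\"obius transformations of $S^n$. For $x,y\in S^n$ we have
$$
|F(x)-F(y)|^2=\frac{|x-y|^2}{\kappa(x)\kappa(y)} .
$$
Thus $F$ has conformal factor $1/\kappa$ on $S^n$, and all the energies considered here are invariant.

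\subsection{Lemma}\label{hull}{\em After a M\"obius transformation, both components of a non-split link contain $0\in\R^4$ in their convex hulls. In this position $L(\gamma_1)\geq2\pi$ and $L(\gamma_2)\geq2\pi$.}

\begin{proof}
If the two convex hulls were disjoint, a hyperplane would separate them strictly, and it would cut $S^3$ in a sphere splitting the link. So they have a common point. This point lies in the open ball, because the points of $S^3$ are extreme and the curves are disjoint. We move it to $0$.

Suppose $L(\gamma_i)<2\pi$, and let $a,b$ divide $\gamma_i$ into two arcs of equal length. Every point $x$ of $\gamma_i$ satisfies $d(a,x)+d(x,b)<\pi$, where $d$ is the spherical distance. Hence
$$
\langle x,a+b\rangle=\cos d(a,x)+\cos d(x,b)>0 .
$$
This is impossible if $0$ is in the convex hull of $\gamma_i$.
\end{proof}

Let $(\gamma_1,\gamma_2)$ be a non-split link in the position of Lemma \ref{hull}, and let $k$ be any of the numbers in the Main Theorem. By Lemma \ref{count}, $N\geq k$ almost everywhere. (If the linking number is zero, $N$ is positive and even.) Proposition \ref{defect} and Lemma \ref{kernel} (iii) give
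\begin{equation}\label{key}
E(\gamma_1,\gamma_2)\geq4\pi k+\frac{\pi-2}{2\pi}L(\gamma_1)L(\gamma_2)+\frac{\pi-3}{2\pi}\int_{\gamma_1}\int_{\gamma_2}\langle x,y\rangle^2\,dy\,dx .
\end{equation}
The second term on the right is at least $2\pi^2-4\pi$. This proves \eqref{main}.

We turn to \eqref{stab}. Suppose that $\delta=E(\gamma_1,\gamma_2)-2\pi^2\leq1$, so that $|\lk(\gamma_1,\gamma_2)|=1$ by \eqref{main}. Parametrize $\gamma_i$ on $\R/2\pi\Z$ with constant speed $\ell_i$, and consider the matrices
$$
A_i=\int_0^{2\pi}\gamma_i(s)\otimes\gamma_i(s)\,ds .
$$
In what follows $c$ and $C$ are positive universal constants. By \eqref{key} and Lemma \ref{hull},
\begin{equation}\label{small}
1\leq\ell_i\leq1+C\delta,\qquad \tr(A_1A_2)\leq C\delta .
\end{equation}
In particular the left side of \eqref{stab} is bounded, so we may assume that $\delta$ is as small as we like.

\subsection{Lemma}\label{planes}{\em After a rotation, the second $\C$-coordinate of $\gamma_1$ and the first $\C$-coordinate of $\gamma_2$ have squared $L^2$ norm at most $C\delta$.}

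\begin{proof}
Let $e$ be a unit eigenvector for the largest eigenvalue of $A_i$. The curve $\gamma_i$ meets $e^\perp$, since it is connected and has $0$ in its convex hull. As its speed is bounded, $|\langle\gamma_i,e\rangle|\leq1/2$ on an interval of length $c$. Hence $\tr A_i-\langle A_ie,e\rangle\geq c$, and the second largest eigenvalue of $A_i$ is bounded below. So $A_i\geq cP_i$ for an orthogonal projection $P_i$ of rank two.

By \eqref{small}, each of
$$
\int|P_2\gamma_1|^2=\tr(A_1P_2),\qquad \int|P_1\gamma_2|^2=\tr(P_1A_2),\qquad \tr(P_1P_2)
$$
is at most $C\delta$. The squared Hilbert--Schmidt norm of $I-P_2-P_1$ equals $2\tr(P_1P_2)$. It follows that $\int|(I-P_2)\gamma_2|^2\leq C\delta$. Now rotate the range of $P_2$ to $\{0\}\times\C$.
\end{proof}

Write $\gamma_1=(\rho e^{i\theta},w)$, where $\rho^2=1-|w|^2$. Lemma \ref{planes} and the bound on the speed give $\sup|w|^3\leq C\delta$, and likewise for $\gamma_2$. So for small $\delta$ the curve $\gamma_1$ lies in the solid torus $T=\{|w|<1/2\}$, the curve $\gamma_2$ lies outside $T$, and
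$$
|\theta'|\leq C,\qquad \int|\theta'|\leq\frac{2\pi\ell_1}{\min\rho}<4\pi .
$$
The degree of $e^{i\theta}$ is therefore $0$ or $\pm1$. It is not $0$, since otherwise $\gamma_1$ would be contractible in $T$ and the linking number would vanish. After an orthogonal transformation of the first factor $\C$, we may assume that the degree is $1$ and that $\theta(0)=0$.

Then $\int\theta'^2=2\pi+\int(\theta'-1)^2$. Integrating the identity
$$
\ell_1^2=|w'|^2+\rho'^2+(1-|w|^2)\theta'^2,
$$
we obtain
$$
\int\big(|w'|^2+\rho'^2+(\theta'-1)^2\big)=2\pi(\ell_1^2-1)+\int|w|^2\theta'^2\leq C\delta .
$$
Together with $\int|w|^2\leq C\delta$, $0\leq 1-\rho\leq|w|^2$ and $\theta(0)=0$, this gives $\|\gamma_1-\hat\gamma_1\|^2_{H^1}\leq C\delta$. The same argument applies to $\gamma_2$, with an orthogonal transformation of the second factor, which does not affect the estimate for $\gamma_1$. The Main Theorem is proved.

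\subsection{Remark}\label{optimal} The exponent in \eqref{stab} cannot be improved. Let $\gamma_1^\varepsilon$ be the radial projection to $S^3$ of the curve $(\cos s,\sin s,\varepsilon\cos2s,0)$. The energy of $(\gamma_1^\varepsilon,\hat\gamma_2)$ is smooth in $\varepsilon$ and minimal at $\varepsilon=0$, so it equals $2\pi^2+O(\varepsilon^2)$.

Suppose that, along a sequence $\varepsilon\to0$, M\"obius images of these links were within $o(\varepsilon)$ of the standard Hopf link in $H^1$, and hence uniformly. The transformations would stay in a compact set, since otherwise one component would shrink to a point. Then $\gamma_1^\varepsilon$ would be within $o(\varepsilon)$ of an affine $2$-plane. But its points with $s=0,\pi/2,\pi,3\pi/2$ span a tetrahedron whose volume is of order $\varepsilon$.

\section{Minimal fillings}

In this section we prove the substitute for Lemma \ref{hull} in higher dimensions. Let $n=p+q+1$.

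\subsection{Proposition}\label{position}{\em If $\Gamma_1,\Gamma_2\subset S^n$ are linked, there is a M\"obius transformation $F$ such that
$$
\int_{F(\Gamma_1)}\phi\geq\sigma_p\,\phi(0)\qquad\mbox{and}\qquad\int_{F(\Gamma_2)}\phi\geq\sigma_q\,\phi(0)
$$
for every convex function $\phi:\R^{n+1}\to[0,\infty)$.}

\medskip

We use the hyperboloid
$$
\Hyp^{n+1}=\{Y\in\R^{1,n+1}:Y_0^2-Y_1^2-\dots-Y_{n+1}^2=1,\ Y_0>0\},
$$
with its metric $g$. Let $r$ be the distance to $o=(1,0,\dots,0)$, so that $Y_0=\cosh r$. Let $z=(Y_1,\dots,Y_{n+1})/Y_0$ be the Klein coordinates, in which geodesics are straight segments. The coordinate functions satisfy $\nabla^2Y_i=Y_i\,g$. Hence
$$
K_i=Y_0\nabla Y_i-Y_i\nabla Y_0=\cosh^2r\,\nabla z_i,\qquad 1\leq i\leq n+1,
$$
is a Killing field, and $|K_i|^2=Y_0^2-Y_i^2\leq\cosh^2r$.

A \emph{chain} will mean a compactly supported integral current or, if we are working with the linking number modulo $2$, a compactly supported rectifiable flat chain modulo $2$. We refer to \cite{federer,simon} for the compactness theorem and the other standard facts about chains. The mass measure of a chain $M$ is denoted by $\|M\|$.

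\subsection{Lemma}\label{jensen}{\em Let $\Gamma\subset\Hyp^{n+1}$ be a closed $C^1$ submanifold of dimension $m\geq1$, and let $M$ be a chain of least mass with boundary $\Gamma$. Suppose that $o\in\spt M\setminus\Gamma$. Then every smooth convex function $\phi:\R^{n+1}\to[0,\infty)$ satisfies
$$
\sigma_m\,\phi(0)\leq\int_\Gamma\left(\phi(z)+\frac{C_\phi}{\cosh r}\right)\frac{d\mathcal H^m}{\sinh^mr},
$$
where $C_\phi=\max_{|z|\leq1}\sum_i|\partial_i\phi(z)|$.}

\begin{proof}
Let $V$ be a smooth vector field. Move $M$ by the flow of $V$ for a time $h$, and restore the boundary by attaching the cylinder swept out by $\Gamma$. This cylinder has mass at most $|h|\int_\Gamma|V|+o(h)$. Since $M$ has least mass,
\begin{equation}\label{variation}
\left|\int\dv_MV\,d\|M\|\right|\leq\int_\Gamma|V|\,d\mathcal H^m .
\end{equation}
In particular $M$ is stationary near $o$. By the monotonicity formula, its density $\Theta$ at $o$ exists and satisfies $1\leq\Theta<\infty$.

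On $\Hyp^{n+1}\setminus\{o\}$ define
$$
W=\frac{\phi(z)}{\sinh^mr}\,\nabla r+B(r)\sum_i\partial_i\phi(z)\,K_i,\qquad B(r)=\int_r^\infty\frac{d\rho}{\cosh^2\rho\,\sinh^m\rho}.
$$
Let $T$ be an $(m+1)$-plane, and let $\nabla^\top$ and $\nabla^\perp$ denote the components of the gradient along $T$ and normal to it. From $\nabla^2r=\coth r\,(g-dr^2)$ we get
$$
\dv_T\left(\frac{\nabla r}{\sinh^mr}\right)=\frac{(m+1)\cosh r}{\sinh^{m+1}r}\,|\nabla^\perp r|^2 .
$$
Also $\dv_TK_i=0$ and $\sum_i\partial_i\phi(z)K_i=\cosh^2r\,\nabla(\phi\circ z)$. Therefore
\begin{align*}
\dv_TW={}&\frac{(m+1)\cosh r}{\sinh^{m+1}r}\,\phi(z)\,|\nabla^\perp r|^2\\
&+\left(\frac1{\sinh^mr}+B'(r)\cosh^2r\right)\langle\nabla^\top r,\nabla^\top(\phi\circ z)\rangle\\
&+B(r)\cosh^2r\sum_{i,j}\partial_i\partial_j\phi(z)\,\langle\nabla^\top z_i,\nabla^\top z_j\rangle .
\end{align*}
The first term is nonnegative because $\phi\geq0$. The second vanishes by the choice of $B$. The third is nonnegative because $\phi$ is convex. Thus $\dv_TW\geq0$.

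We have $B(r)\sinh^mr\leq1-\tanh r\leq\cosh^{-2}r$, and so
\begin{equation}\label{size}
|W|\leq\left(\phi(z)+\frac{C_\phi}{\cosh r}\right)\frac1{\sinh^mr}.
\end{equation}
As $r\to0$ we have $B(r)\sinh^mr\to0$, so that $\sinh^mr\;W=\phi(0)\nabla r+o(1)$.

Let $\eta$ be a smooth function with $\eta=0$ on $[0,\varepsilon/3]$, $\eta=1$ on $[\varepsilon,\infty)$, and $0\leq\eta'\leq2/\varepsilon$. Apply \eqref{variation} to $\eta(r)W$. The ball $B_\varepsilon(o)$ has $\|M\|$-measure $O(\varepsilon^{m+1})$, so as $\varepsilon\to0$,
\begin{equation}\label{flux}
\int_\Gamma|W|\geq\int\eta'(r)\langle\nabla^\top r,W\rangle\,d\|M\|=\phi(0)\int\frac{\eta'(r)|\nabla^\top r|^2}{\sinh^mr}\,d\|M\|+o(1).
\end{equation}
To estimate the last integral, put $\chi(r)=\int_r^\infty\eta'(\rho)\sinh^{-m-1}\!\rho\,d\rho$. For small $\varepsilon$ the field $\chi(r)\nabla Y_0$ vanishes on $\Gamma$, and \eqref{variation} gives
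\begin{align*}
\int\frac{\eta'(r)|\nabla^\top r|^2}{\sinh^mr}\,d\|M\|&=(m+1)\int\chi(r)\cosh r\,d\|M\|\\
&\geq(m+1)\int_0^\varepsilon\eta'(\rho)\,\frac{\|M\|(B_\rho(o))}{\sinh^{m+1}\rho}\,d\rho .
\end{align*}
The right side tends to $\sigma_m\Theta\geq\sigma_m$. The lemma now follows from \eqref{size} and \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{position}]
For $R>0$ let
$$
\Gamma_i^R=\{(\cosh R,\,x\sinh R):x\in\Gamma_i\}\subset\partial B_R(o).
$$
In Klein coordinates its convex hull is $\tanh R\cdot\conv\Gamma_i$. By the compactness theorem there is a chain $M_i^R$ of least mass among those that have boundary $\Gamma_i^R$ and are supported in this hull. The nearest point retraction to a closed convex subset of $\Hyp^{n+1}$ is $1$-Lipschitz, so $M_i^R$ has least mass among all chains with this boundary.

The linking number of two cycles in the boundary of a ball is, up to sign, the intersection number of any two chains that they bound in the ball. Hence the supports of $M_1^R$ and $M_2^R$ have a common point $P_R$, and
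$$
z(P_R)\in\tanh R\cdot(\conv\Gamma_1\cap\conv\Gamma_2).
$$
Because $\Gamma_1$ and $\Gamma_2$ are disjoint, $\conv\Gamma_1\cap\conv\Gamma_2$ is a compact subset of the open unit ball. So the points $P_R$ stay in a compact subset of $\Hyp^{n+1}$, and in particular $P_R\notin\Gamma_i^R$ for large $R$. Along a sequence $R\to\infty$ we can therefore choose isometries $A_R$, with $A_R(P_R)=o$, that converge to an isometry $A$. Let $F$ and $\kappa$ be given by \eqref{lorentz}.

Let $\phi\geq0$ be smooth and convex, and apply Lemma \ref{jensen} to $A_R(M_1^R)$. At the point $A_R(\cosh R,\,x\sinh R)$ we have
$$
z\to F(x),\qquad \frac{\sinh r}{\sinh R}\to\kappa(x),\qquad r\to\infty,
$$
uniformly for $x\in\Gamma_1$. The volume element of $A_R(\Gamma_1^R)$ is $\sinh^pR\,dx$. In the limit we obtain
$$
\sigma_p\,\phi(0)\leq\int_{\Gamma_1}\phi(F(x))\,\kappa(x)^{-p}\,dx=\int_{F(\Gamma_1)}\phi .
$$
The same argument applies to $\Gamma_2$. The general case follows by mollifying $\phi$.
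\end{proof}

\section{Links in higher dimensions}

We now prove Theorem \ref{higher}. By M\"obius invariance we may assume that Proposition \ref{position} holds with $F$ equal to the identity. Taking $\phi=1$, we see that $\Gamma_1$ has volume at least $\sigma_p$.

For $\tau\in[-1,1)$ we have $(1-\tau)^{-q}\geq(1+q\tau)_+$, with equality only at $\tau=0$. For fixed $x$, the function $y\mapsto(1+q\langle x,y\rangle)_+$ is convex and nonnegative. Hence, for every $x\in\Gamma_1$,
\begin{equation}\label{potential}
\int_{\Gamma_2}\frac{dy}{|x-y|^{2q}}\geq2^{-q}\int_{\Gamma_2}(1+q\langle x,y\rangle)_+\,dy\geq2^{-q}\sigma_q .
\end{equation}
Raising this to the power $p/q$ and integrating over $\Gamma_1$ gives \eqref{pq}.

If equality holds in \eqref{pq}, then by continuity it holds in \eqref{potential} for every $x\in\Gamma_1$. This forces $\langle x,y\rangle=0$ for all $x\in\Gamma_1$ and $y\in\Gamma_2$. The linear spans of $\Gamma_1$ and $\Gamma_2$ are then orthogonal subspaces of $\R^{p+q+2}$, of dimensions at least $p+1$ and $q+1$. So these are their exact dimensions. Each $\Gamma_i$ is a closed submanifold of full dimension in the unit sphere of its span, and is therefore the whole sphere. Conversely, $|x-y|^2=2$ on such a pair of spheres, and equality holds.

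Finally, suppose that $p=q$ and that the submanifolds are oriented. By Lemma \ref{kernel} (ii),
$$
D(\tau)\geq\big(D(0)+D'(0)\tau\big)_+ .
$$
Using Proposition \ref{position} as above, and then Lemma \ref{kernel} (i), we get
$$
\int_{\Gamma_1}\int_{\Gamma_2}D(\langle x,y\rangle)\,dy\,dx\geq\sigma_p^2\,D(0)=2^{-p}\sigma_p^2-\sigma_{2p}.
$$
Inequality \eqref{pp} now follows from Lemma \ref{count} (i) and Proposition \ref{defect}. This completes the proof of Theorem \ref{higher}.

\section{Large linking number}

It remains to prove Theorem \ref{large}. We may assume that the linking number is not zero.

\begin{proof}[Proof of Theorem \ref{large} (i)]
We may assume that $\gamma_2$ lies on a great sphere $S$. Approximate both curves by inscribed geodesic polygons, and perturb the vertices slightly, keeping those of $\gamma_2$ on $S$. The length measures converge weakly, so the energies converge, and the linking number is eventually constant. We may therefore assume that $\gamma_1$ crosses $S$ transversely at finitely many points and that $\gamma_2$ has finitely many self-intersections. Cutting at these points decomposes $\gamma_2$ into simple closed curves. Both $E$ and $\lk$ are additive under this decomposition, so we may assume that $\gamma_2$ bounds a disk $\Delta\subset S$.

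The sphere $S$ divides $\gamma_1$ into arcs lying alternately in the two hemispheres. Call an arc \emph{essential} if exactly one of its endpoints belongs to $\Delta$. The linking number is the signed count of the points of $\gamma_1\cap\Delta$. Each such point is an endpoint of exactly one arc in each hemisphere, and the two endpoints of an arc carry opposite signs. So each hemisphere contains at least $|\lk(\gamma_1,\gamma_2)|$ essential arcs.

An essential arc and its mirror image in $S$ form a closed curve that has linking number $\pm1$ with $\gamma_2$. By the Main Theorem, this curve and $\gamma_2$ have energy at least $2\pi^2$. The reflection fixes $\gamma_2$, so the arc itself contributes at least $\pi^2$ to $E(\gamma_1,\gamma_2)$. Adding up the contributions gives $E(\gamma_1,\gamma_2)\geq2\pi^2|\lk(\gamma_1,\gamma_2)|$.

For sharpness, take $\gamma_2=\hat\gamma_2$ and $\gamma_1(s)=(\sqrt{1-\varepsilon^2}\,e^{iks},\varepsilon e^{is})$ with $k\geq1$. These links are embedded, their absolute linking number is $k$, and their energy tends to $2\pi^2k$ as $\varepsilon\to0$.
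\end{proof}

\begin{proof}[Proof of Theorem \ref{large} (ii)]
Project the link to $\R^3$. Parametrize both curves by arc length, regard them as periodic maps on $\R$, and orient them so that the linking number is positive. Put
$$
r(s,t)=|\gamma_1(s)-\gamma_2(t)|,\qquad e(s,t)=1-\det\left(\gamma_1'(s),\gamma_2'(t),\frac{\gamma_1(s)-\gamma_2(t)}{r(s,t)}\right)\geq0 .
$$
By the Gauss formula,
$$
E(\gamma_1,\gamma_2)-4\pi\lk(\gamma_1,\gamma_2)=\iint\frac{e}{r^2},
$$
where the integral is over one period in each variable.

Let $Q(s,t)\subset\R^2$ be the square with center $(s,t)$ and side $r(s,t)/2$. On this square $r$ lies between $\frac12r(s,t)$ and $\frac32r(s,t)$. We claim that
\begin{equation}\label{square}
\int_{Q(s,t)}e\geq\varepsilon_1\,r(s,t)^2
\end{equation}
for a universal constant $\varepsilon_1\in(0,1)$.

If not, then after rescaling and translating there are pairs of unit speed arcs on $[-1/4,1/4]$ with $r(0,0)=1$ and $\int e\to0$. A subsequence converges uniformly to a pair of $1$-Lipschitz arcs. The tensors $\gamma_1'(s)\otimes\gamma_2'(t)$ converge weakly, because their factors depend on different variables. So the limit has $e=0$ almost everywhere, which means that the three vectors in the determinant are orthonormal.

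It follows that $r\equiv1$, and that $\gamma_1'$ and $\gamma_2'$ take their values almost everywhere in two orthogonal subspaces of $\R^3$. One of these subspaces is a line. The corresponding arc lies both on a straight line and on a unit sphere, so it is constant. This contradicts the fact that it has unit speed, and \eqref{square} is proved.

Multiply \eqref{square} by $r(s,t)^{-4}$ and integrate over one period in each variable. For a fixed point $(s',t')$, with $r'=r(s',t')$, the points $(s,t)\in\R^2$ such that $(s',t')\in Q(s,t)$ satisfy $\frac23r'\leq r(s,t)\leq2r'$. Hence they lie in a square of side $r'$. By periodicity and Fubini's theorem,
$$
\varepsilon_1E(\gamma_1,\gamma_2)\leq\Big(\frac32\Big)^4\iint\frac{e}{r^2}\leq6\big(E(\gamma_1,\gamma_2)-4\pi\lk(\gamma_1,\gamma_2)\big).
$$
Thus $(1-\varepsilon_1/6)\,E(\gamma_1,\gamma_2)\geq4\pi\lk(\gamma_1,\gamma_2)$, as required.
\end{proof}

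\subsection{Remark} The infimum of $E/|\lk|$ over all links with nonzero linking number therefore lies in $(4\pi,2\pi^2]$. Whether it equals $2\pi^2$ remains open. Already for linking number $2$, we know only that the infimum of the energy lies between $2\pi^2+4\pi$ and $4\pi^2$.

\end{document}
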